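\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}

\title{The Euler characteristic operator on $\R^n$ can be invertible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{de Rham operator, zero-in-the-spectrum question, Hodge Laplacian, helicity}
\subjclass[2020]{Primary 58J50; Secondary 58A14, 58C40}

\begin{document}

\begin{abstract}
For every $n\ge4$ we construct a complete Riemannian metric on $\R^n$ for which $d+d^*$ has a bounded inverse on $L^2$ forms. Thus Lott's zero-in-the-spectrum question has a negative answer even on $\R^n$. The counterexamples of Farber and Weinberger have dimension at least $6$ and are not contractible. We also show that every closed orientable manifold of dimension at least $3$ has metrics of volume one whose positive Hodge eigenvalues are arbitrarily large in all degrees at once. This settles a question of Tanno in the remaining case, that of $1$-forms.
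\end{abstract}

\maketitle

Let $M^n$ be a complete Riemannian manifold, and let $D=d+d^*$ be its Euler characteristic operator. It is essentially self-adjoint on $L^2$ forms \cite{Ga}, and its square is the Hodge Laplacian $\Delta$. When $M$ is closed, the constant functions prevent $D$ from being invertible. When $M$ is non-compact there is no such evident obstacle, but zero still lies in the spectrum in the familiar examples. For Euclidean space it does so in every degree, and for hyperbolic space in the middle degrees.

Lott's \emph{zero-in-the-spectrum question} \cite{Lo} asks whether this always happens. He showed that it does for surfaces, and Gromov \cite{Gr} conjectured that it does for universal covers of closed aspherical manifolds. Farber and Weinberger \cite{FW} answered the general question negatively in dimensions $n\ge6$; see also \cite{HRS}. Their examples are non-contractible universal covers, whose homology is arranged by surgery. The last part of \cite{Lo} takes up the question for interiors of compact manifolds. As far as we know, no counterexample of that kind, and no contractible one, has been found in any dimension.

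There is a related question for closed manifolds. Tanno \cite{Ta} asked whether the first positive eigenvalue of $\Delta$ on $p$-forms is bounded above as the metric ranges over those of volume one. On orientable surfaces it is \cite{He,YY}. It is not for $p=0$ and $n\ge3$, by Colbois and Dodziuk \cite{CD}, nor for $2\le p\le n-2$, by Gentile and Pagliara \cite{GP}. This left the case $p=1$, where functions and coexact $1$-forms must be controlled together, and we know of no later solution. In dimension $3$, the homogeneous metrics on $S^3$ are analyzed in \cite{HL}. Three-manifolds with uniform expansion properties in degree one are built in \cite{AAGLZ,Zu}, but their topology is unbounded. We answer both questions by one construction.

\begin{theorem}
{\rm(a)} For every $n\ge4$ there is a smooth complete Riemannian metric on $\R^n$ for which $D$ has a bounded inverse. That is, zero is not in the spectrum of $\Delta$ in any degree.

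{\rm(b)} Let $M$ be a closed connected orientable manifold of dimension $n\ge3$, and let $\Lambda>0$. Then $M$ has a smooth metric of volume one for which every positive eigenvalue of $\Delta$, in every degree, is at least $\Lambda$.
\end{theorem}

Both statements fail for $n=2$, by the results just quoted. We leave (a) open for $n=3$. Our metrics come with no curvature bounds and no cocompact symmetry, so Gromov's conjecture is not affected.

Part (a) is motivated in part by Rosenberg's proof \cite{Ro} that the $K$-homology class of $D$ vanishes on a non-compact manifold. He takes a nowhere vanishing vector field, lets $A$ be right Clifford multiplication by it (with a sign depending on parity), and shows that after a conformal change of metric $(D+\lambda A)^2\ge\lambda(\lambda-n)$. We want the metric itself to supply the term $\lambda A$. For a gradient field $\nabla r$ this term is Witten's deformation \cite{Wi}, which amounts to putting an exponential weight in $r$ on the measure. An end $\R_+\times S^3$ whose cross-sections have volume $e^{2\lambda r}$ produces exactly this weight on forms depending only on $r$. The difficulty is that all the other forms on the cross-section must keep a spectral gap while the volume grows. So (a) requires (b) for $S^3$. There we use a weighted Hardy inequality along the outward direction of a graph, and a conformal change to suppress everything off the graph. The new ingredient is a way of weaving the edges of the graph through one another so that their linking numbers nearly cancel.

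The proof rests on two preliminary results. The first is a discrete Hardy inequality, which resembles the estimate for $D+\lambda A$ on an interval. Throughout, $\|\cdot\|$ is the $L^2$ norm and forms are real.

\begin{lemma}\label{hardy}
For $q>1$ there is a constant $C_q$ such that, for all $K$ and all real $a_0,\dots,a_K$,
\[
\sum_{j=0}^{K}q^j|a_j-a_K|^2\le C_q\sum_{j=0}^{K-1}q^j|a_j-a_{j+1}|^2 .
\]
The same holds for $K=\infty$, with $a_\infty=\lim a_j$, whenever the right side is finite.
\end{lemma}

\begin{proof}
Write $q=e^{2\lambda}$. Let $u$ be the piecewise linear function on $[0,K]$ with $u(j)=a_j-a_K$, and put $v=e^{\lambda r}u$. Squaring the deformed operator and using $v(K)=0$ gives
\[
\int_0^K e^{2\lambda r}(u')^2=\|v'-\lambda v\|^2=\|v'\|^2+\lambda^2\|v\|^2+\lambda v(0)^2\ge\lambda^2\int_0^Ke^{2\lambda r}u^2 .
\]
Since $\int_j^{j+1}u^2\ge u(j)^2/4$, the first claim follows. In the second, $a_j$ converges by the Cauchy--Schwarz inequality, and we apply Fatou's lemma.
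\end{proof}

To state the second result we need some notation. For a metric $g$ on a closed manifold, let $P(g)$ be the least constant such that every exact form $\omega$ has a primitive $\eta$ with $\|\eta\|\le P(g)\|\omega\|$. By Hodge theory, $P(g)^{-2}$ is the smallest positive eigenvalue of $\Delta$ on forms of all degrees (cf.\ \cite{Do}).

For a metric $h$ on $S^3$, let $\sigma_h$ be the density-valued quadratic form $\alpha\mapsto|\alpha|_h^2\,d\vol_h$ on covectors. In coordinates,
\[
\sigma_h=\sqrt{\det h}\;h^{-1},\qquad \det\sigma_h=\sqrt{\det h},\qquad h=(\det\sigma_h)\,\sigma_h^{-1}.
\]
So every positive definite $\sigma$ comes from exactly one metric. Write $h\preceq h'$ if $\sigma_h\le2\sigma_{h'}$ everywhere. In that case $d\vol_h\le8\,d\vol_{h'}$, and hence
\begin{equation}\label{mono}
\|\eta\|_h\le\sqrt8\,\|\eta\|_{h'}\qquad\text{for forms $\eta$ of degree $0$ or $1$.}
\end{equation}

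\begin{proposition}
There are smooth metrics $h_1,h_2,\dots$ on $S^3$ and a constant $C$ such that, for every $j$,
\begin{enumerate}
\item $P(h_j)\le C$;
\item $C^{-1}2^j\le\vol(h_j)\le C2^j$;
\item either $h_j\preceq h_{j+1}$ or $h_{j+1}\preceq h_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first build a thickened graph in $\R^3\subset S^3$, with coordinates $(x,y,z)$. For $k\ge0$, let $L_k$ be a family of $4^k$ disjoint closed unit squares in the strip $2k\le x\le2k+1$ of the $(x,y)$-plane. Each square $v$ gives a Euclidean cube $Q_v=v\times[0,1]$.

Put $w_k=4^{-k-2}$. Join each $v\in L_k$ to each $v'\in L_{k+1}$ by a \emph{band}, that is, a smooth embedding
\[
\phi_e:[0,1]\times[0,w_k]\to\R^2,\qquad e=(v,v').
\]
We require $\phi_e$ to be a translation near each end. The ends lie on the right side of $v$ and the left side of $v'$, and the rest of the band lies in $2k+1<x<2k+2$. The ends on a given side of a square have total length at most $1/4$, so we can take them disjoint.

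Away from their ends, take the bands to be thin neighborhoods of arcs in general position. The bands from $L_k$ to $L_{k+1}$ then meet only in a finite number $n_k$ of disjoint \emph{crossings}. Each crossing belongs to two bands, whose transverse coordinates identify it with $[0,w_k]^2$.

Choose a power of two $N_k\ge n_k^2$. Choose $N_k$ disjoint closed intervals $J\subset(0,w_k)$, each of length $w_k/(2N_k)$. These cut out $N_k$ \emph{strands} $\phi_e([0,1]\times J)$ in each band. At a crossing, each strand $a$ of the first band meets each strand $a'$ of the second in a small quadrilateral. Let $(s_{aa'})$ be a Hadamard matrix of order $N_k$, for instance a tensor power of $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. Its entries are $\pm1$ and its operator norm is $\sqrt{N_k}$. We let $a$ pass under $a'$ if $s_{aa'}=1$, and over $a'$ if $s_{aa'}=-1$.

To do this, choose on each strand $a$ a smooth function $z_a$ which vanishes near the ends, equals $-1$ on the quadrilaterals where $a$ passes under, and equals $+1$ on those where it passes over. Let $R_a\subset\R^3$ be the image of
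\[
\Phi_a:[0,1]\times J\times[0,1]\to\R^3,\qquad \Phi_a(p,t)=\bigl(\phi_e(p),\,z_a(p)+t\bigr).
\]
Give $R_a$ the metric for which $\Phi_a$ is an isometry from the Euclidean box. The boxes $R_a$ are pairwise disjoint, and they meet the cubes only in their end faces. Near those faces the metric is the standard one of $\R^3$.

For $K\ge1$, let $\Omega_K$ be the union of the cubes over $L_0,\dots,L_K$ and the boxes joining them. Extend its metric to a smooth metric $\bar g_K$ on $S^3$. The boxes leaving a given cube to the right have total volume $1/8$, so
\[
4^K\le\vol(\Omega_K)\le\tfrac32\,4^K .
\]
From now on, $C$ denotes constants that do not depend on $K$.

We claim that for every smooth function $u$ there is a constant $c$ with
\begin{equation}\label{poinc}
\int_{\Omega_K}|u-c|^2\le C\int_{\Omega_K}|du|^2 .
\end{equation}
Let $m_v$ be the mean of $u$ on $Q_v$. The Poincar\'e and trace inequalities for the unit cube give
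\[
\int_{Q_v}|u-m_v|^2+\int_{\partial Q_v}|u-m_v|^2\le C\int_{Q_v}|du|^2 .
\]
Let $R_a$ join $Q_v$ to $Q_{v'}$, with end faces $F_a$ and $F_a'$ of area $|J|$. Integrating along its length gives
\begin{align*}
|J|\,|m_v-m_{v'}|^2&\le3\int_{F_a}|u-m_v|^2+3\int_{F_a'}|u-m_{v'}|^2+3\int_{R_a}|du|^2,\\
\int_{R_a}|u-m_v|^2&\le2\int_{F_a}|u-m_v|^2+2\int_{R_a}|du|^2 .
\end{align*}
The end faces are disjoint. Summing the first inequality therefore shows that
\[
\mathcal E=\sum_{k<K}4^{-k-1}\sum_{v\in L_k,\ v'\in L_{k+1}}|m_v-m_{v'}|^2\le C\int_{\Omega_K}|du|^2 .
\]
If $a_k$ is the average of the $m_v$ over $L_k$, the $k$th term of $\mathcal E$ equals
\[
\sum_{v\in L_k}|m_v-a_k|^2+\frac14\sum_{v'\in L_{k+1}}|m_{v'}-a_{k+1}|^2+4^k|a_k-a_{k+1}|^2 .
\]
By Lemma~\ref{hardy} with $q=4$, we get $\sum_v|m_v-a_K|^2\le C\mathcal E$. Together with the estimates for $u-m_v$ on the cubes and boxes, this proves \eqref{poinc} with $c=a_K$.

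Next consider closed $L^2$ $2$-forms $B$ on $S^3$. The \emph{helicity} of $B$ is
\[
H(B)=\int_{S^3}\alpha\wedge B,\qquad d\alpha=B .
\]
It depends neither on the primitive $\alpha$ nor on a metric. Its interpretation as an average linking number is classical \cite{Mo,Ar}. The weaving was chosen for the sake of the following estimate.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{lemma}\label{hel}
If $B$ is a closed $L^2$ $2$-form on $S^3$ which vanishes almost everywhere outside $\Omega_K$, then $|H(B)|\le2\|B\|_{\bar g_K}^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{hel}]
Regard $\beta=\iota_{\partial_z}B$ as a family of $1$-forms $\beta_z$ on $\R^2$. Since $B$ is closed and compactly supported in $\R^3$, the form $\int_{-\infty}^z\beta_{z'}\,dz'$ is a primitive of $B$ on $\R^3$. It differs from a primitive on $S^3$ by $du$ with $u\in H^1_{\rm loc}(\R^3)$, and $\int du\wedge B=0$. Hence, up to an overall sign,
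\begin{equation}\label{cross}
H(B)=\iint_{z'<z}\Bigl(\int_{\R^2}\beta_{z'}\wedge\beta_z\Bigr)\,dz'\,dz .
\end{equation}
This is an integral over pairs of points of $\Omega_K$ lying on a common vertical line.

Consider first the pairs in a single box $R_a$. The chart $\Phi_a$ carries $\partial_t$ to $\partial_z$, so we may compute their contribution in that chart. It is at most
\[
\int_{[0,1]\times J}\Bigl(\int_0^1|\iota_{\partial_t}\Phi_a^*B|\,dt\Bigr)^2dp\le\int_{R_a}|B|^2
\]
in absolute value. The same holds for a cube. So all these pairs together contribute at most $\|B\|^2$.

Up to a null set, the remaining pairs lie over crossings. Let $a$ be a strand of a band $e$ from $L_k$ to $L_{k+1}$, and let $O_e$ be the interior of the band. The form equal to $B$ on $R_a$ and to zero elsewhere is closed on $O_e\times\R$, because there $R_a$ is separated from the rest of $\Omega_K$. Its integral over the vertical lines is therefore a closed $L^2$ form $d\psi_a$ on $O_e$. The function $\psi_a$ is constant on each side of the strand. Normalize it to be $0$ on the side where the transverse coordinate $p_2$ is smaller, and let $b_a$ be its value on the other side. Then
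\[
b_a=\int_{[0,1]\times J\times[0,1]}(\Phi_a^*B)(\partial_t,\partial_{p_2}),
\]
so that
\begin{equation}\label{flux}
b_a^2\le|J|\int_{R_a}|B|^2\le\frac1{N_k}\int_{R_a}|B|^2 .
\end{equation}

By our choice of over- and underpasses, a crossing contributes $\sum s_{aa'}\int d\psi_a\wedge d\psi_{a'}$ to \eqref{cross}. Let $\chi_a$ be a smooth function of the transverse coordinate which rises from $0$ to $1$ across the strand $a$. Then $\psi_a-b_a\chi_a$ is supported in that strand, and two strands meet in a compact subset of the interior of the crossing. Stokes' theorem, applied twice, gives
\[
\int d\psi_a\wedge d\psi_{a'}=b_ab_{a'}\int d\chi_a\wedge d\chi_{a'}=\pm b_ab_{a'},
\]
with a sign depending only on the crossing.

Let $I_k$ be the integral of $|B|^2$ over all the boxes from $L_k$ to $L_{k+1}$. By \eqref{flux}, the contribution of the crossing has absolute value
\[
\Bigl|\sum_{a,a'}s_{aa'}b_ab_{a'}\Bigr|\le\sqrt{N_k}\,\Bigl(\sum_ab_a^2\Bigr)^{1/2}\Bigl(\sum_{a'}b_{a'}^2\Bigr)^{1/2}\le\frac{I_k}{\sqrt{N_k}} .
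\]
There are $n_k\le\sqrt{N_k}$ such crossings. So all the crossings together contribute at most $\sum_kI_k\le\|B\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition (continued)]
We now shrink the complement of $\Omega_K$ conformally, a device due to Colin de Verdi\`ere \cite{CV} and used for forms by Jammes \cite{Ja}. Norms and integrals without a subscript refer to $\bar g_K$. Call a smooth function $f$ on $S^3$ \emph{$\varepsilon$-admissible} if
\[
\varepsilon\le f\le1,\qquad f=1\text{ on }\Omega_K,\qquad \vol\bigl(\{f>\varepsilon\}\setminus\Omega_K\bigr)\le\varepsilon^{9/2}.
\]
Such functions exist with $\{f>\varepsilon\}$ inside any given neighborhood of $\Omega_K$. For the metric $g=f^2\bar g_K$, the squared norm of a $p$-form $\omega$ is $\int f^{3-2p}|\omega|^2$.

We claim there is $\varepsilon_K>0$ such that, for $\varepsilon\le\varepsilon_K$ and every $\varepsilon$-admissible $f$,
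\begin{equation}\label{claim}
P(g)\le C,\qquad 4^K\le\vol(g)\le3\cdot4^K .
\end{equation}
The volume bound is immediate.

For exact $1$-forms $du$, let $c$ be the mean of $u$ on $\Omega_K$. Then \eqref{poinc} holds with this $c$. H\"older's inequality and the Sobolev inequality of $(S^3,\bar g_K)$ give
\[
\int_{S^3\setminus\Omega_K}f^3|u-c|^2\le\Bigl(\int_{S^3\setminus\Omega_K}f^{9/2}\Bigr)^{2/3}\|u-c\|_{L^6}^2\le C_K\varepsilon^3\int|du|^2\le C_K\varepsilon^2\|du\|_g^2 ,
\]
where $C_K$ depends on $K$ but not on $f$. So $\|u-c\|_g\le C\|du\|_g$ once $C_K\varepsilon^2\le1$. The Hodge star gives the same bound for exact $3$-forms.

For exact $2$-forms we show that $|H(B)|\le3\|B\|_g^2$ when $\varepsilon$ is small. If not, there are $\varepsilon_i\to0$, $\varepsilon_i$-admissible functions $f_i$, and closed forms $B_i$ with
\[
\int f_i^{-1}|B_i|^2=1,\qquad |H(B_i)|>3 .
\]
Since $f_i\le1$, a subsequence of the $B_i$ converges weakly to a closed form $B$ with $\|B\|\le1$. Moreover
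\[
\int_{S^3\setminus\Omega_K}|B_i|\le\Bigl(\int_{S^3\setminus\Omega_K}f_i\Bigr)^{1/2}\to0,
\]
so $B$ vanishes outside $\Omega_K$. The $\bar g_K$-coexact primitives of the $B_i$ converge strongly by Rellich's theorem, so $H(B_i)\to H(B)$. This contradicts Lemma~\ref{hel}.

On exact $2$-forms, the Laplacian of $g$ is the square of the self-adjoint operator $d*$. If $d{*B}=\kappa B$, then $H(B)=\kappa^{-1}\|B\|_g^2$, and so $|\kappa|\ge1/3$. This proves \eqref{claim}.

For each $K$, let $h_{2K-1}=f^2\bar g_K$ for some $\varepsilon_K$-admissible $f$. Both $h_{2K-1}$ and $h_{2K+1}$ agree with $\bar g_K$ on $\Omega_K$. Hence $\sigma_{\bar g_K}\le2\sigma_{h_{2K\pm1}}$ on some neighborhood $O$ of $\Omega_K$. Choose $\varepsilon\le\varepsilon_K$ so small that $\varepsilon\sigma_{\bar g_K}\le\sigma_{h_{2K\pm1}}$ everywhere. Choose an $\varepsilon$-admissible $\hat f$ with $\{\hat f>\varepsilon\}\subset O$, and put $h_{2K}=\hat f^2\bar g_K$. Since $\sigma_{h_{2K}}=\hat f\sigma_{\bar g_K}$, we have $h_{2K}\preceq h_{2K\pm1}$, which is (3). Properties (1) and (2) follow from \eqref{claim}.
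\end{proof}

\begin{proof}[Proof of Theorem]
We begin with (a) for $n=4$. Define metrics $h(r)$ on $S^3$ for $r\ge2$ as follows. On $[2j,2j+1]$, let $h(r)=h_j$. On $[2j+1,2j+2]$, let
\[
\sigma_{h(r)}=\bigl(1-\chi(r)\bigr)\sigma_{h_j}+\chi(r)\sigma_{h_{j+1}},
\]
where $\chi$ is smooth and non-decreasing, equal to $0$ near the left endpoint and to $1$ near the right one. Give $[2,\infty)\times S^3$ the metric $dr^2+h(r)$, and extend it smoothly over a $4$-ball attached at $r=2$. The result is a Riemannian manifold $X$ diffeomorphic to $\R^4$. It is complete because $r$ is proper and $|dr|=1$, and it has infinite volume.

For $j\ge1$ put
\[
S_j=[2j,2j+1]\times S^3,\qquad Y_j=[2j,2j+3]\times S^3 ,
\]
and let $Y_0$ be the union of $S_1$ and the $4$-ball. The $Y_j$ cover $X$. Only consecutive ones meet, and $Y_{j-1}\cap Y_j=S_j$.
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{lemma}\label{window}
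There is a constant $C$, independent of $j$, with the following properties. Every smooth closed form $\omega$ of degree $1$ or $2$ on $Y_j$ or on $S_j$ has a smooth primitive $\eta$ there with $\|\eta\|\le C\|\omega\|$. Also $\vol(Y_j)\le C2^j$ and $\vol(S_j)\ge C^{-1}2^j$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{window}]
For the single compact ball $Y_0$ this is standard Hodge theory. Let $j\ge1$, and suppose that $h_j\preceq h_{j+1}$; in the other case, reverse the direction of $r$. For $0\le a\le b\le1$,
\[
(1-a)\sigma_{h_j}+a\sigma_{h_{j+1}}\le(1-b)\sigma_{h_j}+(2b-a)\sigma_{h_{j+1}}\le2\bigl((1-b)\sigma_{h_j}+b\sigma_{h_{j+1}}\bigr).
\]
Thus $h(r)\preceq h(t)$ whenever $r\le t$ in $[2j,2j+3]$. With (2) of the Proposition, this gives the volume bounds.

Write $\omega=\omega_r+dr\wedge E_r$, where $\omega_r$ and $E_r$ are forms on $S^3$. Then $d\omega_r=0$ and $\partial_r\omega_r=dE_r$, and
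\[
\|\omega\|^2=\int\bigl(\|\omega_r\|_{h(r)}^2+\|E_r\|_{h(r)}^2\bigr)\,dr .
\]
Choose $s\in[2j+2,2j+3]$ with $\|\omega_s\|_{h_{j+1}}\le\|\omega\|$. The form $\omega_s$ is exact on $S^3$. By the Proposition it has a primitive $\eta_s$ with $\|\eta_s\|_{h_{j+1}}\le C\|\omega\|$. Put
\[
\eta_r=\eta_s+\int_s^rE_t\,dt .
\]
This defines a smooth form $\eta$ on $Y_j$, with no $dr$ component, and $d\eta=\omega$.

If $t$ lies between $r$ and $s$, then either $r\le t$ or $h(r)=h(t)=h_{j+1}$. In both cases $h(r)\preceq h(t)$. Since $\eta_s$ and $E_t$ have degree $0$ or $1$, \eqref{mono} gives
\[
\|\eta_r\|_{h(r)}\le\sqrt8\Bigl(\|\eta_s\|_{h_{j+1}}+\int_{2j}^{2j+3}\|E_t\|_{h(t)}\,dt\Bigr)\le C\|\omega\| .
\]
Now integrate in $r$. The same argument works on $S_j$, where $h(r)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem (continued)]
We show that
\begin{equation}\label{global}
\begin{gathered}
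\text{every smooth closed $L^2$ form $\omega$ of degree $1$ or $2$ on $X$}\\
\text{has a smooth primitive $\eta$ with $\|\eta\|\le C\|\omega\|$.}
\end{gathered}
\end{equation}
Let $\eta_j$ be the primitive on $Y_j$ given by Lemma~\ref{window}, so that $\sum\|\eta_j\|^2\le C\|\omega\|^2$.

In degree $2$ we patch these together as in McGowan's lemma \cite{Mc}. On $S_j$ we have $\eta_j-\eta_{j-1}=du_j$, with $\|u_j\|\le C(\|\eta_j\|+\|\eta_{j-1}\|)$. Let $\chi_j(r)$ rise from $0$ to $1$ in the interior of $S_j$, with $|\chi_j'|\le2$. Put $\eta=\eta_{j-1}+d(\chi_ju_j)$ on $S_j$, and $\eta=\eta_j$ on the part of $Y_j$ that lies in no other $Y_i$. This is the required primitive.

In degree $1$ we have $\omega=du$ on $X$, and $\eta_j=u-c_j$ for constants $c_j$. Comparing $\eta_j$ and $\eta_{j+1}$ on $S_{j+1}$ gives $\sum2^j|c_j-c_{j+1}|^2\le C\|\omega\|^2$. By Lemma~\ref{hardy} with $q=2$, the $c_j$ have a limit $c$, and
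\[
\|u-c\|^2\le2\sum_j\bigl(\|\eta_j\|^2+\vol(Y_j)\,|c_j-c|^2\bigr)\le C\|\omega\|^2 .
\]
This proves \eqref{global}.

Suppose that the spectral subspace $\mathcal H$ of $\Delta$ for $[0,\delta^2]$ is non-zero. It is graded by degree, consists of smooth forms, and is preserved by $d$ and $*$. Take a non-zero homogeneous element of least degree $p$. The Hodge star shows that $p\le2$. If $p=2$, then $\mathcal H$ has no elements of degree $1$ or $3$, so this element is closed. If $p\le1$, then either it or its differential is non-zero and closed. So $\mathcal H$ contains a non-zero closed form $\omega$ of degree at most $2$. The degree is not $0$, since the volume is infinite.

Take $\eta$ as in \eqref{global}. Completeness justifies integration by parts \cite{Ga}, so
\[
\|\omega\|^2=\langle\eta,d^*\omega\rangle\le C\delta\|\omega\|^2 .
\]
Hence $\delta\ge1/C$, which means that $\Delta\ge C^{-2}$ on $X$. The Laplacian of a product is the sum of the Laplacians of the factors, so the same bound holds on $X\times\R^{n-4}$. This proves (a).

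For (b), rescaling shows that it suffices to find smooth metrics on $M$ for which $\vol(g)/P(g)^n$ is arbitrarily large. We do this first for spheres. The Proposition covers $S^3$.

For $S^4$, let $Z\subset X$ be the ball bounded by $r=2K+\frac12$, and let $N$ be its double. This is a smooth Riemannian $4$-sphere of volume comparable to $2^K$. It is covered by the chain consisting of $Y_0,\dots,Y_{K-1}$ and their mirror images, the two halves overlapping in $S_K$.

The proof of \eqref{global} applies to $N$ with a constant independent of $K$. In degree $2$ nothing changes. In degree $1$, apply the finite form of Lemma~\ref{hardy} to each half, and note that the two middle constants $c_{K-1}$ and $c_{K-1}'$ satisfy $2^K|c_{K-1}-c'_{K-1}|^2\le C\|\omega\|^2$. The argument just given for $\mathcal H$, applied to an eigenspace with positive eigenvalue, now shows that $P(N)\le C$.

For $n>4$, put $W=Z\times[0,1]^{n-4}$ and $T=N\times(\R/2\Z)^{n-4}$. The product formula gives $P(T)\le C$. The reflections in the factors generate a finite group $G$ of isometries of $T$, with fundamental domain $W$. Let $G_0$ be the orientation-preserving subgroup. The double $W'$ of $W$ is bi-Lipschitz homeomorphic to $S^n$. We may therefore regard $W'$ as $S^n$ with a measurable metric $g$, uniformly equivalent to the round one, and of volume $\vol(N)$. The definition of $P(g)$ still makes sense, using $L^2$ forms and the weak differential.

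There is a Lipschitz map $\Theta:T\to W'$ which sends each $\gamma W$ isometrically onto one half of $W'$ or the other, according to whether $\gamma\in G_0$. Up to a constant factor in the norm, $\Theta^*$ identifies the $L^2$ forms on $W'$ with the $G_0$-invariant $L^2$ forms on $T$. It commutes with $d$ on smooth forms, and hence with the weak differential by density. Conversely, if $d\Theta^*\eta=\Theta^*\omega$, then pairing with pull-backs of test forms shows that $d\eta=\omega$. The primitive of least norm of a $G_0$-invariant exact form is $G_0$-invariant. Therefore $P(g)\le P(T)\le C$.

To smooth $g$, choose smooth metrics $g_i\to g$ almost everywhere, all uniformly equivalent to the round metric. Their volumes converge, and we claim that $\limsup P(g_i)\le P(g)$. Let $\omega_i$ be an exact form with $\|\omega_i\|_{g_i}=1$ whose least primitive has $g_i$-norm $P(g_i)$. Let $\eta_i$ be its coexact primitive for the round metric. Pass to a subsequence realizing the upper limit, along which $\eta_i\to\eta$ strongly and $\omega_i\to\omega=d\eta$ weakly in $L^2$. By weak lower semicontinuity $\|\omega\|_g\le1$, so $\omega$ has a primitive $\eta'$ with $\|\eta'\|_g\le P(g)$. Then $\eta'+\eta_i-\eta$ is a primitive of $\omega_i$ whose $g_i$-norm tends to $\|\eta'\|_g$. This proves the claim, and letting $K\to\infty$ proves (b) for $S^n$.

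Finally we pass to $M\cong S^n\mathbin{\#}M$. Much more precise results on small connected summands are in \cite{AT}, but a crude bound is enough here. Start with any smooth metric $g$ on $S^n$. Changing it by a factor of at most $2$, which changes $P(g)$ and $\vol(g)$ by factors depending only on $n$, we may assume that it is Euclidean on a very small ball. After rescaling, this ball is $\{|x|\le4\}$ and $P(g)\ge1$.

Let $M'$ be $M$ minus an open ball. Give it a fixed metric in which a collar of the boundary is the Euclidean annulus $\{1\le|x|\le4\}$, the boundary being $|x|=4$. Glue $M'$ to $S^n\setminus\{|x|<1\}$ along this annulus. We obtain a metric $g'$ on $M$ with $\vol(g')\ge\vol(g)/2$. In the rest of the proof, $C$ depends only on $M'$.

Let $\omega$ be a smooth exact $p$-form on $M$. On $M'$ we have $\omega=d\eta_1$ with $\|\eta_1\|\le C\|\omega\|$. Let $\chi$ be a fixed cutoff function on $M'$ which vanishes where $|x|\ge3$ and equals $1$ off the set $\{|x|\ge2\}$. Then $\omega-d(\chi\eta_1)$ can be regarded as a closed form on $S^n$ that vanishes on $\{|x|\le2\}$. It is exact, because if $p=n$ its integral is $\int_M\omega=0$. So it has a primitive $\eta_2$ on $S^n$ with $\|\eta_2\|\le CP(g)\|\omega\|$, and $\eta_2$ is closed on $\{|x|\le2\}$.

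If $p=1$, then $\eta_2$ is constant on this ball, and we extend it over $M$ by that constant. If $p\ge2$, write $\eta_2=d\zeta$ on the ball with $\|\zeta\|\le C\|\eta_2\|$. Subtract $d(\chi'\zeta)$, where $\chi'$ is a fixed cutoff function supported in $\{|x|<2\}$ and equal to $1$ on $\{|x|\le3/2\}$, and extend the result over $M$ by zero. In either case, adding $\chi\eta_1$ gives a primitive of $\omega$ of norm at most $CP(g)\|\omega\|$. Thus $P(g')\le CP(g)$, and $\vol(g')/P(g')^n$ can be made arbitrarily large.
\end{proof}

\end{document}
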